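\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theo]{Remark}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bH{\mathbf{H}}
\newcommand\la{\lambda}
\newcommand\eps{\epsilon}
\newcommand\one{\mathbf{1}}
\newcommand\mc{\mathcal}

\begin{document}
\title[Restriction and multiplier theorems with trapping]{Restriction and spectral multiplier theorems on asymptotically conic manifolds with trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guillarmou, Hassell and Sikora proved the Stein--Tomas restriction estimate, and a sharp spectral multiplier theorem, on nontrapping asymptotically conic manifolds. They asked whether the first survives hyperbolic trapping under the pressure condition, and whether the second survives arbitrary trapping. We answer both questions.

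In the first part we show, with no assumption on curvature or conjugate points, that the pressure condition gives the restriction estimate for $1\le p<2(n+1)/(n+3)$. At the endpoint we obtain the restricted weak type estimate, and the strong estimate with the factor $(\log\la)^{(n-1)/(n+1)}$. In the second part we construct a compactly supported perturbation of the Euclidean metric for which exactly this factor is needed. We also show that elliptic trapping raises the Bochner--Riesz index to $n|1/p-1/2|$, so that the multiplier theorem fails by half a derivative.
\end{abstract}
\maketitle

\section{Introduction}

This article determines what becomes of the Stein--Tomas theorem, and of the multiplier theorem that it implies, on asymptotically conic manifolds with trapped geodesics. For the Laplacian $\bH$ on $\RR^n$, the Stein--Tomas theorem is the bound
\begin{equation}\label{restr}
\|dE_{\sqrt\bH}(\la)\|_{L^p\to L^{p'}}\le C\la^{n(1/p-1/p')-1}
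\end{equation}
on the spectral measure, for $1\le p\le p_c:=2(n+1)/(n+3)$.

Let $(M,g)$ be asymptotically conic, of dimension $n\ge3$. Thus $M$ is compact with boundary, and $g=dr^2+r^2g_\partial(x)$ near $\partial M$, where $x=1/r$ is a boundary defining function and $g_\partial(x)$ is a smooth family of metrics on $\partial M$. Let $\bH=\Delta_g+V\ge0$, with $V\in x^3C^\infty(M)$ real and with no eigenvalue or resonance at zero. Guillarmou, Hassell and Sikora \cite[Theorem 1.3]{GHS} (see also \cite{Ch}) proved \eqref{restr} for $1\le p\le p_c$ and bounded $\la$, and for all $\la>0$ if $g$ is nontrapping. They also showed \cite[Theorem 1.1]{GHS} that \eqref{restr}, for a given $p$ and all $\la$, implies
\begin{equation}\label{mult}
\sup_{\alpha>0}\|F(\alpha\sqrt\bH)\|_{L^p\to L^p}\le C\|F\|_{H^s},\qquad F\text{ even},\quad \operatorname{supp}F\subset[-1,1],
\end{equation}
for $s>n(1/p-1/2)$. In \cite[Section 9]{GHS} they asked whether \eqref{restr} holds when the trapped set is hyperbolic and satisfies the pressure condition, and whether \eqref{mult} holds whatever the trapping.

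We recall these notions. Let $\varphi_t$ be the geodesic flow on $S^*M$. The trapped set $K$ is the union of its bounded trajectories. It is \emph{hyperbolic} if the contact hyperplane over $K$ has an invariant splitting $E^u\oplus E^s$ into exponentially expanded and contracted subbundles. With $J^u_t=|\det d\varphi_t|_{E^u}|$, the \emph{pressure condition} is
\[
\mc P(1/2):=\lim_{\eps\to0}\limsup_{t\to\infty}\frac1t\log\sup_Z\sum_{\rho\in Z}J_t^u(\rho)^{-1/2}<0,
\]
where $Z$ runs over the $(t,\eps)$-separated subsets of $K$. Under these two assumptions Nonnenmacher--Zworski \cite{NZ} and Datchev \cite{Da} proved that, for large $\la$,
\begin{equation}\label{res}
\|x(\bH-\la^2\pm i0)^{-1}x\|_{L^2\to L^2}\le C\la^{-1}\log\la .
\end{equation}
(The case $V=0$ is in \cite{Da}, and a Neumann series adds the potential.) We write $\mc V$ for the vertical bundle of $S^*M\to M$. Our main result is the following.

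\begin{theo}\label{main}
Assume that $K$ is hyperbolic and $\mc P(1/2)<0$. Then:
\begin{itemize}
\item[(A)] Estimate \eqref{restr} holds for all $\la>0$ and $1\le p<p_c$.
\item[(B)] At the endpoint, for $\la\ge2$,
\[
\|dE_{\sqrt\bH}(\la)\|_{L^{p_c,1}\to L^{p_c',\infty}}\le C\la^{\frac{n-1}{n+1}},\qquad
\|dE_{\sqrt\bH}(\la)\|_{L^{p_c}\to L^{p_c'}}\le C(\la\log\la)^{\frac{n-1}{n+1}}.
\]
\item[(C)] Estimate \eqref{restr} holds for all $\la>0$ and $1\le p\le p_c$ if
\begin{equation}\label{nonsplit}
\dim(E^u\cap\mc V)+\dim(E^s\cap\mc V)<n-1\quad\text{at every point of }K.
\end{equation}
In this part the pressure condition can be weakened to \eqref{res}.
\item[(D)] The logarithm in {\rm(B)} is sharp. For each $n\ge3$ there is a metric $g$ on $\RR^n$, Euclidean outside a compact set, with $K$ hyperbolic, $\mc P(1/2)<0$, and
\[
\limsup_{\la\to\infty}\,(\la\log\la)^{-\frac{n-1}{n+1}}\|dE_{\sqrt{\Delta_g}}(\la)\|_{L^{p_c}\to L^{p_c'}}>0 .
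\]
\end{itemize}
\end{theo}

So the answer to the first question is positive for $p<p_c$ and negative for $p=p_c$. The endpoint loss does not affect multipliers. By (A) we have \eqref{mult} for $p<p_c$, and interpolating between exponents just below $p_c$ and the trivial case $p=2$, $s>1/2$ gives

\begin{cor}\label{cor}
If $K$ is hyperbolic and $\mc P(1/2)<0$, then \eqref{mult} holds for $1\le p\le p_c$ and $s>n(1/p-1/2)$.
\end{cor}

The answer to the second question is negative. Suppose that there are $\la_j\to\infty$ and functions $u_j$, supported in a fixed compact set, with
\begin{equation}\label{qm}
\|u_j\|_2=1,\qquad\|(\Delta_g-\la_j^2)u_j\|_2=O(\la_j^{-\infty}).
\end{equation}
This happens when there is a generic elliptic closed geodesic \cite{Ra}, and for the connected sum of $\RR^n$ with a round sphere in \cite[Section 8.3]{GHS}.

\begin{theo}\label{BR}
Let $g$ be a metric on $\RR^n$, Euclidean outside a compact set, that satisfies \eqref{qm}. Let $1\le p\le\infty$, $p\ne2$. Then
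\[
\sup_{\la>0}\|(1-\Delta_g/\la^2)_+^\delta\|_{L^p\to L^p}=\infty\qquad\text{for }0\le\delta<n|1/p-1/2|.
\]
Consequently \eqref{mult} fails for every $s<n|1/p-1/2|+1/2$.
\end{theo}

Both thresholds are optimal, since the estimates above them follow from heat kernel bounds; see \cite{DOS} and \cite[Proposition 2.9]{GHS}.

\begin{remark}
The closest earlier result is due to Z.~Zhang \cite{ZZ}, who proved \eqref{restr} for $1<p\le p_c$ on asymptotically Euclidean surfaces that are negatively curved on a sufficiently large neighbourhood of the trapped set. For hyperbolic ends, see Han \cite{Han} and Huang, Sogge, Tao and Zhang \cite{HSTZ}. Lossless Strichartz estimates were obtained by Burq, Guillarmou and Hassell \cite{BGH} under the pressure condition, with negative curvature near the trapped set. On closed manifolds, sharp estimates for spectral windows of length $1/\log\la$ were proved by Huang and Sogge \cite{HS} in nonpositive and negative curvature, and by C.~Zhang \cite{CZ} without conjugate points and for Anosov flows. Several of these works need no pressure condition, but all of them exclude conjugate points along trapped geodesics.
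\end{remark}

\begin{remark}
If the trapped geodesics have no conjugate points, the left side of \eqref{nonsplit} is zero. Indeed, a decaying Jacobi field on a half-line that vanishes at the endpoint extends by zero to a null vector of the nonnegative index form. The extension is then smooth, hence zero. Thus (C) covers this case and also allows conjugate points. A condition like \eqref{nonsplit} occurs in the work of Canzani and Galkowski \cite{CG} on averages of eigenfunctions.
\end{remark}

\begin{remark}
We also extend the spatially cut-off estimate of \cite[Theorem 1.3(C)]{GHS}, which allows arbitrary trapping, from asymptotically Euclidean ends to all asymptotically conic ends, and to $p=1$. See Remark~\ref{ext}.
\end{remark}

As in \cite{BGH}, we recover the logarithm in \eqref{res} by following the wave group up to a time $c\log\la$. With conjugate points there is no dispersive estimate for such times, and we replace it in two steps. In Section~\ref{packets} we use a theorem of Blair and Sogge to reduce matters to matrix elements between Gaussian wave packets. For the weak type estimate, only packets of \emph{equal} width occur. Their matrix elements are controlled by the supremum of the Weyl symbol of the propagator, and in Section~\ref{returns} we show that this supremum decays exponentially. Here it is essential that, by the $TT^*$ device of \cite{GHS}, we need only consider trajectories that begin and end near the same point of $S^*M$. Section~\ref{infinity} treats a neighbourhood of infinity, and Section~\ref{proof} completes the proof of (A)--(C). In the example for (D), given in Section~\ref{example}, a single beam refocuses $\log\la$ times, with a different width each time. Theorem~\ref{BR} is proved in Section~\ref{elliptic}.

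Throughout, $\la$ is large, and
\[
h=1/\la,\qquad d=n-1,\qquad q=p_c'=2(d+2)/d .
\]

\part{Restriction estimates with hyperbolic trapping}

In this part we assume \eqref{res}. We have $dE_{\sqrt\bH}(\la)=(2\pi)^{-1}P(\la)P(\la)^*$, where $P(\la)$ is the Poisson operator \cite{HV}. It therefore suffices to estimate
\[
u=P(\la)f,\qquad f\in C^\infty(\partial M),\quad\|f\|_{L^2(\partial M)}=1 .
\]
This function solves $(\bH-\la^2)u=0$. Near $\partial M$ it equals $r^{-d/2}(e^{-i\la r}a_-+e^{i\la r}a_+)$, where $a_\pm\in C^\infty(M)$ have boundary values $f_\pm$ of norm one \cite{Me}. By \eqref{res} and Stone's formula,
\begin{equation}\label{loc}
\|u\|_{L^2(X)}^2\le C_X\log\la\qquad\text{for each compact }X\subset M^\circ .
\end{equation}

\section{Estimates near infinity}\label{infinity}

\begin{prop}\label{far}
There are constants $r_0<r_1$ such that
\[
\int_{r_0\le r\le R}|u|^2\,dg\lesssim R\quad(R\ge r_0),\qquad \|u\|_{L^q(r\ge r_1)}\lesssim\la^{1/q}.
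\]
\end{prop}

\begin{proof}
Write $dg=r^db(x,y)\,dr\,dy$, where $dy$ is the volume form of $g_\partial(0)$, and put $w=(r^db)^{1/2}u$. Then $|u|^qdg$ is comparable to $|w|^qr^{-2}dr\,dy$, and
\[
-w''+r^{-2}\Lambda_xw=\la^2w .
\]
Here $\Lambda_x$ is a smooth family of self-adjoint operators on $\partial M$ with the principal symbol of $\Delta_{g_\partial(x)}$, and $\Lambda_0$ differs from $\Delta_{g_\partial(0)}$ by a constant. Unmarked norms are those of $L^2(\partial M)$.

\emph{The $L^2$ estimate.} As in \cite{CV}, consider
\[
\mc E(r)=\|w'\|^2+\la^2\|w\|^2-r^{-2}\langle\Lambda_xw,w\rangle=2\|w'\|^2-\tfrac12(\|w\|^2)'' .
\]
It tends to $4\la^2$ as $r\to\infty$. If $r_0$ is large and $r\ge r_0-1$, then
\[
\mc E'=r^{-3}\langle(2\Lambda_x+x\partial_x\Lambda_x)w,w\rangle\ge r^{-3}(\|\nabla_yw\|^2-C\|w\|^2).
\]
Let $m=\sup_{R\ge r_0}R^{-1}\int_{r_0}^R\|w\|^2dr$, which is finite. Using \eqref{loc} on $[r_0-1,r_0]$, we get
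\[
\mc E(r)+\int_r^\infty t^{-3}\|\nabla_yw(t)\|^2dt\le C(\la^2+m).
\]
Average this against a bump function in $[r_0-1,r_0]$. By the second formula for $\mc E$, the average of $\mc E$ is at least $-C\log\la$. Hence $\int_{r_0}^\infty r^{-3}\|\nabla_yw\|^2dr\lesssim\la^2+m$. Now integrate $\la^2\|w\|^2\le\mc E+Cr^{-2}(\|\nabla_yw\|^2+\|w\|^2)$ over $[r_0,R]$. This gives $\la^2m\lesssim\la^2+m$, so that
\begin{equation}\label{mor}
m\lesssim1,\qquad\int_{r_0}^\infty r^{-3}\|\nabla_yw\|^2dr\lesssim\la^2 .
\end{equation}

\emph{The $L^q$ estimate.} Take an even $\psi\in C_c^\infty(-2,2)$ equal to one on $[-1,1]$. For $N\in\{\la,2\la,4\la,\dots\}$ put $\psi_N=\psi(N^{-1}\sqrt{\Delta_{g_\partial(0)}})$ and $r_N=r_1N/\la$, with $r_1\ge2r_0$ large. Let $\beta_\la=\psi_\la$, and $\beta_N=\psi_N-\psi_{N/2}$ for $N>\la$. Since $\Lambda_0$ commutes with $\psi_N$, we have $\|[\Lambda_x,\psi_N]\|\lesssim N/r$. On the shell $r_N\le r\le2r_N$ we write
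\begin{equation}\label{LP}
w=(1-\psi_N)w+\sum_{N'\le N}\beta_{N'}w .
\end{equation}

The local form of Sogge's estimate \cite{Sog,KTZ}, rescaled, bounds the $L^q$ norm of a function $v$ on this shell by
\[
C\la^{1/q}\big(r_N^{-1/2}\|v\|_{L^2}+r_N^{1/2}\la^{-1}\|(\bH-\la^2)v\|_{L^2}\big),
\]
with norms taken over $r_N/2\le r\le4r_N$. The first term of \eqref{LP} therefore contributes $O(\la^{1/q}(e_N+r_N^{-1}))$, where $e_N^2=\la^{-2}\int_{r_N/2}^{4r_N}r^{-3}\|\nabla_yw\|^2dr$. By \eqref{mor}, $\sum(e_N+r_N^{-1})^2\lesssim1$.

Next consider $v=\beta_Nw$ on $r\ge r_N$. Put $\tilde\Lambda=\psi_{2N}\Lambda_x\psi_{2N}$ and $\Theta=(\la^2-r^{-2}\tilde\Lambda)^{1/2}$, which is comparable to $\la$. Then $\|v''+\Theta^2v\|\lesssim Nr^{-3}\|w\|$. The functions $v_\pm=\frac12(v\pm(i\Theta)^{-1}v')$ satisfy
\[
\|(\partial_r\mp i\Theta)v_\pm\|\lesssim N^2\la^{-2}r^{-3}(\|v_+\|+\|v_-\|)+N\la^{-1}r^{-3}\|w\| ,
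\]
and $\|v_\pm\|\to\|\beta_Nf_\pm\|$ at infinity. Gronwall's inequality and \eqref{mor} give
\[
\sup_{r\ge r_N}\|v_\pm\|+\int_{r_N}^\infty\|(\partial_r\mp i\Theta)v_\pm\|\,dr\lesssim c_N:=\|\beta_Nf_+\|+\|\beta_Nf_-\|+\la/N .
\]
After conjugation by $e^{\pm i\la r}$ and the change of variable $t=N/(\la r)\in(0,1/r_1]$, the operator $\partial_r\mp i\Theta$ becomes $dt/dr$ times
\[
\partial_t\mp iNt^{-2}\big(1-(1-t^2N^{-2}\tilde\Lambda)^{1/2}\big).
\]
This is a semiclassical evolution with parameter $1/N$. Its symbol is uniformly smooth, and equals $\frac12|\mu|^2+O(t)$ near the microsupport of $v_\pm$. The semiclassical Strichartz estimate \cite{KTZ} and Duhamel's formula give $\|v_\pm\|_{L^q(dt\,dy)}\lesssim N^{1/q}c_N$. Since $r^{-2}|dr|=(\la/N)|dt|$, the norm of $\one_{r\ge r_N}\beta_Nw$ in $L^q(r^{-2}dr\,dy)$ is $O(\la^{1/q}c_N)$. Finally $\sum c_N^2\lesssim1$, so the Littlewood--Paley inequality on $\partial M$ \cite{BGT} and Minkowski's inequality control the second term of \eqref{LP}.
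\end{proof}

\begin{remark}\label{ext}
We used \eqref{loc} only on $r_0-1\le r\le r_0$. There it holds without any dynamical assumption, by the exterior resolvent estimate of Cardoso and Vodev \cite{CV}. Together with \eqref{sup} below, this proves \eqref{restr} for $\one_{r\ge2r_1}dE_{\sqrt\bH}(\la)\one_{r\ge2r_1}$ and $1\le p\le p_c$ on every asymptotically conic manifold.
\end{remark}

\section{Wave packet estimates imply $L^q$ estimates}\label{packets}

Fix $\rho_0\in S^*M$. Choose coordinates $z=(s,y)\in\RR\times\RR^d$ in which $g$ is Euclidean at $0$ and $\rho_0=(0,ds)$. Let $Q$ be a semiclassical pseudodifferential operator, with kernel supported in this chart, that is microsupported in a small neighbourhood $\Omega$ of $\rho_0$. Fix $\iota>0$ much smaller than $1$ and the injectivity radius, and $\beta\in C_c^\infty(-\iota/2,\iota/2)$ with integral one. Put
\[
U(t)=e^{it(\la-\sqrt\bH)},\qquad B=\int\beta(t)U(t)\,dt,\qquad T=QB,\qquad T_sf=(Tf)(s,\cdot).
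\]
We use three known facts about short times.
\begin{itemize}
\item[(a)] $T_s:L^2(M)\to L^2(\RR^d)$ is bounded uniformly in $s$ and $h$, because the flow is transversal to the slices \cite{KTZ}. The same holds with $T$ replaced by $h^{-j}(hD)^\alpha(h^2\Delta_g-1)^jT$.
\item[(b)] By the wave parametrix \cite[Chapter 5]{Sog}, the kernel of $TT^*$ is
\[
\mc K(z,z')=(h|z-z'|)^{-d/2}\sum_\pm e^{\pm i\operatorname{dist}(z,z')/h}b_\pm(z,z'),\qquad|\partial^\alpha b_\pm|\lesssim|z-z'|^{-|\alpha|}.
\]
\item[(c)] $\|T\|_{L^2\to L^{q,2}}\lesssim h^{-1/q}$. This is the Lorentz space form of Sogge's estimate, due to Bak and Seeger \cite{BaS}, applied to the compactly supported quasimode $Tf$.
\end{itemize}
For a measurable set $S$, define $\tau_S$ by $|S|=\tau_S(h\tau_S)^{d/2}$. A bound $\|w\|_{L^{q,\infty}}\lesssim h^{-1/q}$ is equivalent to $\|w\|_{L^2(S)}^2\lesssim\tau_S$ for all $S$. For $h\le\tau\le1$, let $\mc G_\tau$ be the family of Gaussians
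\[
\phi(y)=\ell^{-d/2}e^{i\eta_0\cdot y/h}e^{-|y-y_0|^2/2\ell^2},\qquad\ell=(h\tau)^{1/2},\quad(y_0,\eta_0)\in\RR^{2d}.
\]
The next proposition is a variable coefficient relative of the inverse Strichartz inequalities (see \cite{BV}), in which the measure of $S$ prescribes the width of the packet.

\begin{prop}\label{inv}
There is $\vartheta>0$ with the following property. If $\tau$ is the point of $[h,1]$ nearest to $\tau_S$, then
\[
\|Tf\|_{L^2(S)}\lesssim\tau_S^{1/2}\|f\|_2^{1-\vartheta}\sup_{s,\ \phi\in\mc G_\tau}|\langle T_sf,\phi\rangle|^\vartheta .
\]
\end{prop}

We shall use the following form of \cite[Theorem 1.1]{BlS}. Fix $q_*\in(2(n+2)/n,q)$. On a closed $n$-manifold, if $\hbar\le1$ and $\|(\hbar^2\Delta-1)^jv\|_2\le\hbar^j$ for $0\le j\le n$, then
\begin{equation}\label{KN}
\|v\|_{q_*}\le C\hbar^{-\frac d2(\frac12-\frac1{q_*})}\sup_{\mc T}\|v\|_{L^2(\mc T)}^{\vartheta_0}.
\end{equation}
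Here $\vartheta_0=\vartheta_0(n,q_*)>0$, and $\mc T$ runs over the $\hbar^{1/2}$-neighbourhoods of unit geodesic segments.

We need $C$ to be uniform when $v$ is supported in a small fixed ball on which the metric is close to the flat one. This follows from the statement itself. Consider the metrics on a torus that agree with the flat metric to infinite order at one point. Those satisfying \eqref{KN} with a given $C$ form a closed set, and by Baire's theorem one such set has interior. That interior contains a metric which is flat near the point. It therefore contains all small perturbations of this metric that are supported in a nearby ball.

\begin{proof}[Proof of Proposition~\ref{inv}]
Let $\|f\|_2=1$, $w=Tf$ and $\|w\|^2_{L^2(S)}=\eps\tau_S$, so that $\eps\lesssim1$. Write $X\gtrapprox Y$ for $X\ge c\eps^CY$. We must find $s$ and $\phi\in\mc G_\tau$ with $|\langle T_sf,\phi\rangle|\gtrapprox1$.

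We may assume that $\tau_S=\tau$. Indeed, if $\tau_S>1$ then $\tau_S\lesssim1/\eps$, and we cut $S$ into $O(\eps^{-C})$ pieces of measure at most $h^{d/2}$. If $\tau_S<h$ then $\|w\|_\infty^2\ge\eps h^{-d}$. Since $\|\nabla w\|_\infty\lesssim h^{-1-d/2}$ by (a), the function $w$ then has mass $\gtrapprox h$ in a cube of side $h$.

\emph{Step 1: localization to a cube.} Let $\delta>0$ be small, and tile the chart by cubes of side $\tau$. Let $S'$ be the union of those intersections of $S$ with a cube that have measure at most $\delta^{2n}|S|$. By (a), the part $|s-s'|\le\delta\tau$ of $\one_{S'}TT^*\one_{S'}$ has norm $O(\delta\tau)$. To the rest we apply Schur's test and (b), separating $|z-z'|\le\tau/\delta$ from $|z-z'|>\tau/\delta$. This gives the bound
\[
C(h\delta\tau)^{-d/2}\delta^{-n}\delta^{2n}|S|+C(h\tau/\delta)^{-d/2}|S|\lesssim\delta\tau .
\]
For $\delta=c\eps$ we obtain $\|w\|_{L^2(S')}^2\le\eps\tau/2$. At most $\delta^{-2n}$ cubes remain, so $\|w\|^2_{L^2(S\cap\mc C)}\gtrapprox\tau$ for one cube $\mc C$. After subdividing, we may take its side to be a small fixed multiple of $\tau$.

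\emph{Step 2: localization to a tube.} We claim that $w$ has mass $\gtrapprox\tau$ in a union of $O(\tau/\ell)$ grid cubes of side $\ell$. This is trivial if $\tau\lesssim h$. Otherwise let $\chi$ be a cutoff adapted to $\mc C$, and dilate $\tau^{d/2}\chi w$ and the metric by a factor comparable to $1/\tau$. After a linear change of coordinates, the new metric is as close to the flat one as we wish. By (a), the new function $v$ satisfies the hypothesis of \eqref{KN} up to a constant, with $\hbar\sim h/\tau$. It has mass $\gtrapprox1$ on a set of measure $O(\hbar^{d/2})$, so H\"older's inequality gives $\|v\|_{q_*}\gtrapprox\hbar^{-\frac d2(\frac12-\frac1{q_*})}$. By \eqref{KN}, $v$ has mass $\gtrapprox1$ in some $\mc T$. Undoing the dilation proves the claim.

\emph{Step 3: from a tube to a packet.} Let $\chi_i\ge0$ be smooth bumps adapted to these cubes, and set $w_1=\sum\chi_iw$. Then $\langle w_1,w\rangle=\eps_1\tau$ with $1\gtrsim\eps_1\gtrapprox1$. Also $\|w_1\|_2^2\lesssim\eps_1\tau$ and $\|w_1\|_1\lesssim\tau\ell^{d/2}$. Since $\langle w_1,w\rangle=\langle T^*w_1,f\rangle$, we have
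\[
\langle TT^*w_1,w_1\rangle\ge\eps_1^2\tau^2 .
\]
With $\delta=c\eps_1$, the region $|s-s'|\le\delta\tau$ contributes at most $\eps_1^2\tau^2/2$. The $s$-lengths of the cubes add up to $O(\tau)$. Hence there are $z'$, $i$ and $s$, with $|s-s'|\ge\delta\tau$, such that
\[
|\langle w(s,\cdot),\Phi\rangle|\gtrapprox1,\qquad\Phi(y)=\ell^{d/2}\chi_i(s,y)\,\mc K((s,y),z').
\]
Expand the phases in (b) to first order about the centre $y_0$ of $\chi_i$. Since $\ell^2=h\tau$ and $\ell\le\tau$, the function $\Phi$ is a sum of two terms $\ell^{-d/2}e^{i\eta_0\cdot y/h}\Phi_0((y-y_0)/\ell)$, where $\Phi_0$ is supported in a fixed ball and $\|\Phi_0\|_{C^j}\lesssim\delta^{-C_j}$. By the coherent state reproducing formula, $\Phi$ is an integral of elements of $\mc G_\tau$ against a measure of total variation $O(\delta^{-C})$. One of these elements is the required $\phi$.
\end{proof}

We apply this to the operators and matrix elements
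\[
G_k=T_sU(k)T_{s'}^*,\qquad m_k(\tau,\tau')=\sup\big\{|\langle G_k\phi',\phi\rangle|:\ s,\,s',\ \phi\in\mc G_\tau,\ \phi'\in\mc G_{\tau'}\big\}.
\]

\begin{cor}\label{twice}
There is $\vartheta_1>0$ such that, for all $k$ and $S$,
\begin{align}
\|\one_STU(k)T^*\one_S\|_{L^2\to L^2}&\lesssim\tau_S\sup_\tau m_k(\tau,\tau)^{\vartheta_1},\label{weak}\\
\|TU(k)T^*\|_{L^{p_c}\to L^q}&\lesssim h^{-2/q}\sup_{\tau,\tau'}m_k(\tau,\tau')^{\vartheta_1}.\label{strong}
\end{align}
\end{cor}

\begin{proof}
Let $v$ be a unit vector supported in $S$, and $f=U(k)T^*v$. Then $\|f\|_2\lesssim\tau_S^{1/2}$ by (c). With $\tau$ as in Proposition~\ref{inv} and $\phi\in\mc G_\tau$, that proposition and (a) give
\[
|\langle T_sf,\phi\rangle|\le\|TU(-k)T_s^*\phi\|_{L^2(S)}\lesssim\tau_S^{1/2}m_k(\tau,\tau)^\vartheta .
\]
A second application, to $f$, gives \eqref{weak}.

Taking the supremum over $S$ in Proposition~\ref{inv} bounds $\|Tf\|_{q,\infty}$ for any $f$. By (c) and the inequality $\|w\|_q\lesssim\|w\|_{q,2}^{2/q}\|w\|_{q,\infty}^{1-2/q}$, we get
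\[
\|Tf\|_q\lesssim h^{-1/q}\|f\|_2^{1-\vartheta'}\sup_{s,\ \tau,\ \phi\in\mc G_\tau}|\langle T_sf,\phi\rangle|^{\vartheta'}
\]
for some $\vartheta'>0$. Applying this twice in the same way gives \eqref{strong}.
\end{proof}

\section{The propagator between two nearby sections}\label{returns}

\subsection{Geometry of the return map}
The section $\Sigma_s\subset S^*M$ over the slice at height $s$ has symplectic coordinates $\zeta=(y,\eta)\in\RR^{2d}$ near $\rho_0$. Fix $s$ and $s'$. A \emph{return of length $k$} is a trajectory from a point $\zeta'\in\Sigma_{s'}\cap\Omega$ to a point $\zeta\in\Sigma_s\cap\Omega$ whose duration is within $\iota$ of $k$. Since $\iota$ and $\Omega$ are small, either endpoint determines the return. We thus have a partially defined symplectic map $\kappa_k:\zeta'\mapsto\zeta$, whose differential we denote by $A$.

Near infinity $r$ is convex along geodesics, so all returns lie in a fixed compact set. For the same reason, if $\rho_0\notin K$ and $\Omega$ is small, there are no returns for large $k$. If $\rho_0\in K$, then $T_{\rho_0}\Sigma_0$ is the contact hyperplane, so $\RR^{2d}=E^u\oplus E^s$ and $\mc V=\{y=0\}$.

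\begin{lem}\label{dyn}
Let $K$ be hyperbolic and $\rho_0\in K$. If $\Omega$ is small, there are $k_0$ and $\gamma>0$ such that the following hold for $k\ge k_0$, uniformly in $s,s'$.
\begin{itemize}
\item[(i)] $|\det(I+A)|\ge1$. If $\mc P(1/2)<0$, then for every $\zeta_0\in\RR^{2d}$,
\[
\sum_{\zeta'+\kappa_k(\zeta')=2\zeta_0}|\det(I+A(\zeta'))|^{-1/2}\lesssim e^{-\gamma k}.
\]
\item[(ii)] If \eqref{nonsplit} holds at $\rho_0$, then $\|\partial y/\partial\eta'\|\gtrsim e^{\gamma k}$.
\end{itemize}
\end{lem}

\begin{proof}
As $\Omega$ shrinks to $\rho_0$, any limit of points on returns either lies on the trajectory of $\rho_0$ or has a trajectory bounded in both directions. So all returns lie in any prescribed neighbourhood of $K$ once $\Omega$ is small. Invariant cone fields persist near a hyperbolic set \cite[Sections 6.4, 17.4]{KH}. Hence, for small $\gamma$ and any small $\eps>0$, we can choose $\Omega$, $k_0$ and $\eps_0>0$ so that
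\begin{equation}\label{cone}
|v^s|\le\eps^{-1}|v^u|\ \Longrightarrow\ |(Av)^s|\le\eps|(Av)^u|\ \text{ and }\ |Av|\ge10e^{\gamma k}|v|,
\end{equation}
and likewise for $A^{-1}$ with $u$ and $s$ exchanged. The same holds when $v$ and $Av$ are replaced by the differences of the initial and of the final points of two returns that stay $\eps_0$-close for $0\le t\le k$.

(i) By \eqref{cone}, $A$ has an invariant $d$-plane in each narrow cone. The eigenvalues have modulus at least $10$ on one plane and at most $1/10$ on the other. So $|\det(I+A)|$ is at least $(9/10)^{2d}$ times the Jacobian of $A$ on the first plane, and in particular at least one. Let $\psi$ be a continuous extension of $\partial_t\log J_t^u|_{t=0}$ from $K$. If $\Omega$ is small, the unstable cone field gives
\begin{equation}\label{jac}
|\det(I+A)|\gtrsim\exp\Big(\int_0^k\psi(\varphi_t\zeta')\,dt-\gamma k\Big).
\end{equation}

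Suppose that two returns with midpoint $\zeta_0$ stay $\eps_0$-close. If their initial points differ by $v$, their final points differ by $-v$. Either \eqref{cone} or its backward version applies, and gives $|v|\ge10|v|$. So the returns coincide, and the sum in (i) runs over a $(k,\eps_0)$-separated set.

We may assume that $\mc P(1/2)<-5\gamma$, and that $\psi$ varies by at most $\gamma$ on balls of radius $\eps_0$. For some large $L$, a maximal $(L,\eps_0/4)$-separated set $Z\subset K$ satisfies $\sum_Z(J^u_L)^{-1/2}\le e^{-4\gamma L}$. After shrinking $\Omega$, each segment of duration $L$ of a return stays within $\eps_0/3$ of the trajectory of a point of $Z$. This codes a separated set of returns injectively by words of length $\lfloor k/L\rfloor$ in the alphabet $Z$. By \eqref{jac}, the sum is $O(e^{\gamma k}e^{-4\gamma k})$.

(ii) Let $\mc V_1$ be a complement of $E^s\cap\mc V$ in $\mc V$. If $\eps$ is small, \eqref{cone} applies to all of $\mc V_1$. By \eqref{nonsplit}, $\dim\mc V_1>\dim(E^u\cap\mc V)$, so $Av$ is orthogonal to $E^u\cap\mc V$ for some unit vector $v\in\mc V_1$. A vector that is orthogonal to $E^u\cap\mc V$ and makes a small angle with $E^u$ makes an angle bounded below with $\mc V$. Thus the $y$-component of $Av$ has size $\gtrsim e^{\gamma k}$.
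\end{proof}

\subsection{Structure of $G_k$}
From now on $k_0\le k\le c_0\log\la$, with $c_0$ so small that each of the finitely many factors $e^{Ck}$ below is at most $h^{-1/100}$. Call a semiclassical Fourier integral operator \emph{tame} if it is a sum of $O(e^{Ck})$ oscillatory integrals, supported on boundedly overlapping patches of size $e^{-C'k}$, whose generating functions and amplitudes have $C^j$ norms $O(e^{C_jk})$. We may increase $C'$ by a partition of unity. The constants in the method of stationary phase depend polynomially on finitely many derivatives and on the inverse Hessian. So one application of it to tame data has error $O(he^{Ck})$ relative to the leading order. The following lemma is of a familiar kind; compare \cite{Vo}.

\begin{lem}\label{tame}
We have $G_k=\tilde G_k+O_{L^2\to L^2}(he^{Ck})$, where $\tilde G_k$ is a tame Fourier integral operator of order zero associated to $\kappa_k$. Its principal symbol, relative to the symplectic half-density, is bounded uniformly in $k$.
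\end{lem}

\begin{proof}
Let $\tilde Q$ be a compactly microlocalized pseudodifferential operator with $\tilde QT_{s'}^*=T_{s'}^*+O(h^\infty)$. Since $M$ has bounded geometry, the $C^j$ norms of $\varphi_t$ are $O(e^{C_j|t|})$. Every Lagrangian plane is uniformly transversal to some coordinate Lagrangian plane. So for $0\le l\le k$ the graph of $\varphi_l$ has tame generating functions in mixed coordinates. Let $F_l$ be a tame operator with the phase and principal symbol of $U(l)\tilde Q$. This symbol is that of $\tilde Q$ transported by the flow, up to a Maslov factor.

At frequencies comparable to $\la$, the operator $U(1)$ is a Fourier integral operator with uniform bounds. Stationary phase therefore gives $U(1)F_l=F_{l+1}+O(he^{Ck})$ in operator norm. As $U(1)$ is unitary, these errors add, and $U(k)\tilde Q=F_k+O(khe^{Ck})$. By (a), we may replace $U(k)$ by $F_k$ in $G_k$.

It remains to compose $F_k$ with the fixed operators $T_s$ and $T_{s'}^*$. One of their two time integrals restricts the graph to $S^*M$, and the other has a fixed smooth weight. The restrictions to the slices are transversal, because the flow is transversal to $\Sigma_s$ and $\Sigma_{s'}$. One more application of stationary phase gives $\tilde G_k$. Its symbol is a product of the symbols of $Q$ and $Q^*$, the autocorrelation of $\beta$, and smooth factors evaluated at the two endpoints.
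\end{proof}

\begin{prop}\label{decay}
Let $K$ be hyperbolic and $\Omega$ small. There is $\gamma_1>0$ such that, for $|k|\le c_0\log\la$ and $\tau,\tau'\in[h,1]$:
\begin{itemize}
\item[(i)] if $\mc P(1/2)<0$, then $m_k(\tau,\tau)\lesssim e^{-\gamma_1|k|}$;
\item[(ii)] if \eqref{nonsplit} holds, then $m_k(\tau,\tau')\lesssim e^{-\gamma_1|k|}$.
\end{itemize}
\end{prop}

\begin{proof}
By (a) and by taking adjoints, we may assume that $k\ge k_0$. We may replace $G_k$ by $\tilde G_k$, which is zero if $\rho_0\notin K$. So let $\rho_0\in K$.

(i) The Weyl symbol of $\tilde G_k$ at $\zeta_0=(y_0,\eta_0)$ is
\[
\sigma(\zeta_0)=\int\tilde G_k(y_0+v/2,\,y_0-v/2)\,e^{-iv\cdot\eta_0/h}\,dv .
\]
On each patch, the stationary points of this integral are the points of the graph of $\kappa_k$ with $\zeta+\zeta'=2\zeta_0$. They are nondegenerate because $|\det(I+A)|\ge1$. The leading term has modulus $2^d|\det(I+A)|^{-1/2}$ times that of the principal symbol. This is the midpoint formula familiar from Berry's work on scars \cite{Be}. By Lemma~\ref{dyn}(i),
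\[
\|\sigma\|_\infty\lesssim e^{-\gamma k}+he^{Ck}.
\]
Now $\langle\tilde G_k\phi',\phi\rangle=\int\sigma W$, where $W$ is the cross Wigner function of $\phi'$ and $\phi$. If both lie in $\mc G_\tau$, they are phase space translates of one Gaussian, and $|W|$ is a translate of its Wigner function. Thus $\|W\|_1$ depends only on $d$, which proves (i).

(ii) By Lemma~\ref{dyn}(ii), on each sufficiently small patch there are indices $i,l$ with $|\partial y_i/\partial\eta'_l|\gtrsim e^{\gamma k}$. Freeze $y_i$ and $y'_l$ in the kernel of this piece. Then $\eta'_l$ is determined by the remaining initial variables, and these are mapped symplectically to the remaining final variables. By stationary phase in $\eta_l'$, the frozen kernel is a tame Fourier integral operator on $L^2(\RR^{d-1})$ associated to this map, of norm $O((he^{\gamma k})^{-1/2})$. The norm of $\phi\in\mc G_\tau$ in $L^1_{y_i}L^2(\RR^{d-1})$ is $C(h\tau)^{1/4}$. So each patch contributes $O((\tau\tau')^{1/4}e^{-\gamma k/2})$ to $\langle\tilde G_k\phi',\phi\rangle$.

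If $\tau'\le h^{1/4}$, the sum over all patches is $O(h^{1/16}e^{Ck})$. Otherwise $\phi'$ is microlocalized in a ball of radius $h^{1/3}$, and up to $O(h^\infty)$ only boundedly many patches contribute.
\end{proof}

\section{Proof of Theorem~\ref{main}, parts (A), (B) and (C)}\label{proof}

Bounded $\la$ are covered by \cite[Theorem 1.3(A)]{GHS}. For large $\la$, let $N=\lfloor c_0\log\la\rfloor$ and
\[
\mc A=\frac1N\sum_{j=1}^NBU(j)=a(\la-\sqrt\bH).
\]
Here $a(0)=1$, and $a$ is rapidly decreasing, uniformly in $N$. The operator $a(\la-\sqrt\bH)+a(\la+\sqrt\bH)$ is a superposition of the operators $\cos(t\sqrt\bH)$ with $|t|\le N+1$, and it multiplies $u$ by $1+a(2\la)$. Let $X_N$ be the $(N+1)$-neighbourhood of the chart. By \eqref{loc} and Proposition~\ref{far}, $\|\one_{X_N}u\|_2^2\lesssim N$. Finite speed of propagation therefore gives
\[
Qu=Q\mc A(\one_{X_N}u)+O_{L^q}(h^\infty).
\]
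Moreover,
\[
(Q\mc A)(Q\mc A)^*=\frac1N\sum_{|k|<N}\Big(1-\frac{|k|}N\Big)TU(k)T^* .
\]
If $\mc P(1/2)<0$, then \eqref{weak} and Proposition~\ref{decay}(i) give $\|\one_SQ\mc A\|^2\lesssim\tau_S/N$ for every $S$. Hence $\|Qu\|_{q,\infty}\lesssim\la^{1/q}$. Under \eqref{nonsplit}, we use \eqref{strong} and Proposition~\ref{decay}(ii) instead, and get $\|Qu\|_q\lesssim\la^{1/q}$.

On the compact set $X=M^\circ\setminus\{r>r_1\}$, ellipticity shows that $u$ is a finite sum of terms $Qu$, up to $O(h^\infty)$. Together with Proposition~\ref{far}, this gives
\begin{equation}\label{final}
\|u\|_{L^{q,\infty}(M)}\lesssim\la^{1/q},
\end{equation}
and the same bound in $L^q(M)$ in case (C). By $TT^*$ we obtain the first estimate in (B) and the endpoint of (C).

Elliptic regularity on balls of radius $h$, and \eqref{final}, give
\begin{equation}\label{sup}
|u(z)|\lesssim h^{-n/2}\|u\|_{L^2(B(z,h))}\lesssim\la^{d/2}.
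\end{equation}
For $p'>q$ it follows that $\|u\|_{p'}\lesssim\|u\|_{q,\infty}^{q/p'}\|u\|_\infty^{1-q/p'}\lesssim\la^{d/2-n/p'}$. This proves (A) and completes (C). Finally, by \eqref{final} and \eqref{sup},
\[
\int_X|u|^q\lesssim|X|+\int_1^{C\la^{d/2}}\la\,\frac{d\alpha}\alpha\lesssim\la\log\la .
\]
With Proposition~\ref{far}, and since $2/q=(n-1)/(n+1)$, this proves the second estimate in (B).\qed

\part{Counterexamples}

\section{An example with hyperbolic trapping}\label{example}

In this section we prove part (D) of Theorem~\ref{main}. We place a thin lens on a degenerate closed geodesic, so that the return map is close to a product of H\'enon horseshoes \cite{DN}.

\subsection{The metric}
Let $\omega=d^{-1/2}(1,\dots,1)\in\RR^d$. In cylindrical coordinates $(\theta,y)\in(\RR/\ZZ)\times\{1+2\pi\omega\cdot y>0\}$, the Euclidean metric is $|dy|^2+(1+2\pi\omega\cdot y)^2d\theta^2$. We consider metrics $|dy|^2+e^{2F(\theta,y)}d\theta^2$ that agree with it for $|y|\ge1/10$. Their unit speed geodesics satisfy
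\[
\dot y=\eta,\qquad\dot\eta=(1-|\eta|^2)\nabla_yF,\qquad\dot\theta=\pm e^{-F}(1-|\eta|^2)^{1/2}.
\]
Take a radial nonincreasing $\chi\in C_c^\infty(|y|<1/10)$ with $\chi(0)=1$ and $\chi<1$ elsewhere. Put
\[
F_0=\log\big(1+2\pi(1-\chi(y))\,\omega\cdot y\big).
\]
Then $F_0=O(|y|^3)$, and $\partial_\omega F_0>0$ for $y\ne0$. For $F=F_0$, the geodesics with $|\eta|=1$ are straight lines. Along the others $\omega\cdot y$ is convex, and strictly so where $y\ne0$. Hence the only trapped geodesic is the circle $y=0$.

We now choose a large $a$, then a larger $R$, and then a small $\eps$. Let $\Xi$ be smooth and nondecreasing, with $\Xi(t)=t$ for $t\le R$, and constant for large $t$. Define $W$ on $\RR^d$ by
\[
W(0)=0,\qquad\partial_iW(Y)=a\,\Xi(Y_i^2-2Y_i).
\]
Let $b\ge0$ be the $1$-periodic function obtained by rescaling a fixed bump of integral one to width $\eps^{1/4}$ at each integer. Let $\chi_1\in C_c^\infty(|y|<1/10)$ equal one near $0$. Our metric $g$ is given by
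\[
F=F_0(y)+\eps^2\chi_1(y)\,b(\theta)\,W(y/\eps).
\]

\begin{lem}
For suitable $a$, $R$ and $\eps$, with $a$ as large as we please, the trapped set of $g$ is hyperbolic and $\mc P(1/2)<0$.
\end{lem}

\begin{proof}
Since $\nabla W$ is bounded, $F\to F_0$ in $C^1$ as $\eps\to0$. Limits of trapped geodesics are trapped, so $|y|+|\eta|=o(1)$ on $K$. By time reversal it suffices to treat the part of $K$ where $\dot\theta>0$. There we use $\theta$ as time, and set $Y=y/\eps$ and $Z=\eta/\eps$. Then
\begin{equation}\label{YZ}
Y'=\alpha_1Z,\qquad Z'=\alpha_2\big(b(\theta)\nabla W(Y)+\eps^{-1}\nabla F_0(\eps Y)\big),
\end{equation}
with scalars $\alpha_1,\alpha_2=1+o(1)$. The last term is $o(1)|Y|$ and has nonnegative $\omega$-component.

We first bound $(Y,Z)$ on $K$. If $R\ge d$, then $\partial_\omega W\ge-a\sqrt d$ everywhere, and $\partial_\omega W\ge0$ outside a ball $\mc B$ that depends only on $d$. So $\omega\cdot Z$ decreases only while $Y\in\mc B$, and by at most $2a\sqrt d$ in any unit time interval. If it ever exceeded a large constant $C_1(a,d)$, then $\omega\cdot Y$ would sweep past $\mc B$ in less than unit time and tend to infinity. Using also backward time, we conclude that $|\omega\cdot Z|\le C_1$ on $K$.

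By \eqref{YZ}, each bump of $b$ therefore contains a time at which $\partial_\omega W(Y)\le3C_1$. Fix $R$ so large that this inequality forces $Y_i^2-2Y_i\le R-1$ for all $i$. Then $Y$ is bounded at these marked times. Let $Z_*=\sup|Z|$ along the trajectory, so that $\sup|Y|\le C(1+Z_*)$. Between consecutive marked times, the $\alpha_1$-weighted mean of $Z$ is bounded, and the oscillation of $Z$ is at most $C+o(1)Z_*$. Hence $(Y,Z)$ is bounded on $K$, uniformly in $\eps$.

On bounded sets, the return map of \eqref{YZ} to $\theta=1/2$ converges in $C^1$ to free motion with one kick $Z\mapsto Z+\nabla W(Y)$. The limits of trapped trajectories are bounded orbits of this map whose kicks occur where $\Xi$ is the identity. The successive values $X_j$ of any coordinate $Y_i-1$ at the kicks thus satisfy
\[
X_{j+1}-2X_j+X_{j-1}=a(X_j^2-1).
\]
For a bounded solution, $X_*=\sup|X_j|$ obeys $a(X_*^2-1)\le4X_*$. So $X_*\le2$ and $|X_j^2-1|\le8/a$. The linearized recursion is $\delta_{j+1}+\delta_{j-1}=(2+2aX_j)\delta_j$, and $|2+2aX_j|\ge a$. In $\RR^d\times\RR^d$, the cone $|\delta_{j+1}|\ge|\delta_j|$ is therefore strictly invariant and expanded by more than $a/2$ in forward time. The opposite cone has the same properties in backward time. This also applies to the difference of two orbits with the same signs of all the $X_j$, and it persists for small $\eps$.

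It follows that $K$ is hyperbolic, and that its trajectories are determined by their sequences of signs. Per return, the entropy is at most $d\log2$ and the unstable Jacobian grows at least like $(a/2)^d$. The pressure is negative when $a>8$.
\end{proof}

The metric is now fixed. Near $y=0$ we have $F=-ab(\theta)|y|^2+O(|y|^3)$. So $y=0$ is a closed geodesic of length one, and its Jacobi equation is scalar:
\[
J''+2abJ=0 .
\]
The monodromy has trace close to $2-2a$, so its eigenvalues are $-m$ and $-1/m$ with $m\ge a$. Let $J_u$ and $J_s$ be corresponding real solutions. Since $J_u(\theta+1)=-mJ_u(\theta)$, the function $J_u$ has a zero. After translating $\theta$ and normalizing,
\[
J_u(0)=0,\qquad J_u'(0)=J_s(0)=1 .
\]
At this point of $K$ we have $E^u=\mc V$, so \eqref{nonsplit} fails.

\subsection{The lower bound}
We wind a Gaussian beam around the geodesic for a logarithmic time, as in the quasimode construction of \cite{EN}. Put $J=J_s+iJ_u$, so that $\operatorname{Im}(J'/J)=|J|^{-2}$. For $\theta\in\RR$, the function
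\[
G(\theta,y)=\la^{d/4}J(\theta)^{-d/2}\exp\Big(\frac{i\la J'(\theta)}{2J(\theta)}|y|^2\Big)
\]
solves $2i\la\partial_\theta G+\sum\partial_{y_i}^2G=2ab\la^2|y|^2G$. Consequently $(\Delta_g-\la^2)(\chi_1e^{i\la\theta}G)$ is $O(\la^{1/2}e^{C|\theta|})$ in $L^2_y$. The Wronskian of $J(\cdot+j)$ and $\bar J$ has modulus $m^j+m^{-j}$, so a Gaussian integral gives
\begin{equation}\label{orth}
|\langle G(\theta+j,\cdot),G(\theta,\cdot)\rangle|=C_d\,(m^j+m^{-j})^{-d/2},\qquad j\in\ZZ .
\end{equation}
Let $N=\lfloor c\log\la\rfloor$ with $c$ small. Take $\psi\in C_c^\infty(-2,2)$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$, and set
\[
v(\theta,y)=\chi_1(y)\sum_{j\in\ZZ}\psi\Big(\frac{\theta+j}N\Big)e^{i\la(\theta+j)}G(\theta+j,y).
\]
Up to $O(\la^{1/2}e^{CN})$, the function $(\Delta_g-\la^2)v$ is the same sum with $\psi$ replaced by $-2i\la N^{-1}\psi'$. By \eqref{orth},
\begin{equation}\label{vqm}
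\|v\|_2\lesssim N^{1/2},\qquad\|(\Delta_g-\la^2)v\|_2\lesssim\la N^{-1/2}.
\end{equation}

For $j_0\le j<N$, with $j_0$ a large constant, consider the disjoint sets
\[
S_j=\big\{m^{-2j}\le\theta\le2m^{-2j},\ |y|\le\tfrac12\la^{-1/2}m^{-j}\big\}.
\]
Since $|J(\theta+l)|^2=m^{2l}J_u(\theta)^2+m^{-2l}J_s(\theta)^2$, on $S_j$ we have
\[
\tfrac12m^{|l-j|-j}\le|J(\theta+l)|\le3m^{|l-j|-j},\qquad l\in\ZZ .
\]
If $m$ is large in terms of $d$, the $j$th term of $v$ dominates the sum of the others on $S_j$, and $|v|\gtrsim\la^{d/4}m^{jd/2}$ there. As $|S_j|\sim\la^{-d/2}m^{-j(d+2)}$ and $qd/2=d+2$, each $S_j$ contributes $\gtrsim\la$ to $\|v\|_q^q$. Thus
\begin{equation}\label{vq}
\|v\|_q\gtrsim(\la\log\la)^{1/q}.
\end{equation}

Let $D$ be the supremum of $\|dE_{\sqrt{\Delta_g}}\|_{L^{p_c}\to L^q}$ over $I=[\la/2,2\la]$, and let $v_1=\one_I(\sqrt{\Delta_g})v$. By \eqref{vqm}, $v_1=\Phi(\sqrt{\Delta_g})f$ with $\Phi(t)=\one_I(t)(1+iN(t-\la))^{-1}$ and $\|f\|_2^2\lesssim N$. By $TT^*$,
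\[
\|v_1\|_q^2\le D\|\Phi\|_2^2\|f\|_2^2\lesssim D .
\]
Also $\|v-v_1\|_q\lesssim\|v-v_1\|_{H^1}\lesssim\la^{-1}\|(\Delta_g-\la^2)v\|_2\lesssim1$. So \eqref{vq} gives $D\gtrsim(\la\log\la)^{2/q}$, which proves (D).\qed

\section{Bochner--Riesz means with elliptic trapping}\label{elliptic}

We prove Theorem~\ref{BR}. Its last assertion follows from the first, because $(1-t^2)_+^\delta\in H^s$ for $s<\delta+1/2$. By duality we may take $p<2$. Assume, for a contradiction, that the means of order $\delta$ are uniformly bounded on $L^p$, where $\beta:=n(1/p-1/2)-\delta>0$. We shall show that a sufficiently accurate quasimode can then be improved indefinitely.

For $E\ge1$ and $0<\eps\le1$, put
\[
\Pi=-i\eps(\Delta_g-E-i\eps)^{-1},\qquad\Phi_{E,\eps}(t)=\frac{\eps^2}{(t-E)^2+\eps^2},
\]
so that $\Phi_{E,\eps}(\Delta_g)=\frac12(\Pi+\Pi^*)$. The identity
\[
(\sigma-z)^{-1}=(\delta+1)\int_0^\infty(t-\sigma)_+^\delta(t-z)^{-\delta-2}\,dt,\qquad\sigma\ge0,\quad\operatorname{Im}z>0,
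\]
gives $\|\Pi\|_{L^p\to L^p}\lesssim(E/\eps)^\delta$. (This relation between Bochner--Riesz means and resolvents is studied in \cite{RG}.) Fix $\nu>0$ so small that $\min(\beta-n\nu,\frac12-\nu)\ge\nu$. Let $\one_\eps$ be the indicator function of the ball $r\le\eps^{-\nu}$.

\begin{lem}\label{leak}
For small $\eps$, we have $\|(1-\one_\eps)\Phi_{E,\eps}(\Delta_g)\one_\eps\|_{L^2\to L^2}\le CE^C\eps^{\nu/4}$.
\end{lem}

\begin{proof}
We write $\lessapprox$ for inequalities up to a factor $CE^C$. By complex conjugation it suffices to treat $\Pi$. Let $f=\one_\eps f$ be a unit vector, and $v=\Pi f$. Then $\|v\|_{H^2}\lessapprox1$ and $\|v\|_p\lessapprox\eps^{-\delta-n\nu}$. On the shell $\mc S=\{1/\eps\le r\le2/\eps\}$, H\"older's inequality gives
\begin{equation}\label{shell}
\eps^{n/2}\|v\|_{L^1(\mc S)}\lessapprox\eps^{\beta-n\nu}\le\eps^\nu .
\end{equation}
Fix $\chi\in C_c^\infty(\RR^n)$ equal to one near the set where $g$ is not Euclidean. Let $R_0$ be the Euclidean resolvent at $\zeta^2=E+i\eps$, where $\operatorname{Im}\zeta\sim\eps E^{-1/2}$. Then
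\[
(1-\chi)v=R_0f_1+R_0f_2,\qquad f_1=-i\eps(1-\chi)f,\quad f_2=-[\Delta_g,\chi]v .
\]
The Euclidean limiting absorption principle gives
\[
\|R_0f_1\|_2^2=\eps^{-1}\operatorname{Im}\langle R_0f_1,f_1\rangle\lesssim\eps^{-1}\|\langle r\rangle f_1\|_2^2\lesssim\eps^{1-2\nu}.
\]
The function $f_2$ is supported in a fixed ball, and $\|f_2\|_2\lessapprox1$. By the asymptotics of the kernel of $R_0$, for large $r$ and $\omega\in S^{n-1}$,
\[
R_0f_2(r\omega)=e^{i\zeta r}r^{-d/2}a(\omega)+O(E^Cr^{-d/2-1}),\qquad a(\omega)=c_n\zeta^{(n-3)/2}\hat f_2(\zeta\omega).
\]
So on $r\ge\eps^{-\nu}$, the function $v$ equals $e^{i\zeta r}r^{-d/2}a$ plus an error of $L^2$ norm $\lessapprox\eps^{\nu/2}$. Comparing with \eqref{shell} gives $\|a\|_1\lessapprox\eps^{1/2+\nu/2}$. Since $\|a\|_{C^j}\lessapprox1$ for each $j$, interpolation yields
\[
\|a\|_2\lessapprox\|a\|_1^{1-\nu/4}\lessapprox\eps^{1/2+\nu/4}.
\]
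The $L^2$ norm of the main term is thus $\lesssim(\operatorname{Im}\zeta)^{-1/2}\|a\|_2\lessapprox\eps^{\nu/4}$.
\end{proof}

Let $\mu(E,\eps)$ be the norm of the compact nonnegative operator $\one_\eps\Phi_{E,\eps}(\Delta_g)\one_\eps$. We claim that, if $E^C\eps^{\nu/4}$ is small enough,
\begin{equation}\label{step}
\mu(E,\eps)\ge\tfrac14\quad\Longrightarrow\quad\mu(E',\eps/2)\ge\tfrac14\ \text{ for some $E'$ with }|E'-E|\le2\eps .
\end{equation}
Let $f$ be a unit eigenvector with eigenvalue $\mu=\mu(E,\eps)$. By Lemma~\ref{leak}, $\|(\Phi_{E,\eps}(\Delta_g)-\mu)f\|_2$ is small. The equation $\Phi_{E,\eps}(t)=\mu$ has at most two solutions, both within $2\eps$ of $E$. Outside their $\eps/10$-neighbourhoods, $|\Phi_{E,\eps}-\mu|$ exceeds an absolute constant. So for one solution $E'$, the spectral measure of $f$ gives mass at least $1/3$ to $\{|t-E'|\le\eps/10\}$. On that interval $\Phi_{E',\eps/2}\ge25/26$. Since $f=\one_{\eps/2}f$, this proves \eqref{step}.

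Now take $E_0=\la_j^2$ and $\eps_0=E_0^{-L}$, choosing first $L$ and then $j$ large. By \eqref{qm}, $\mu(E_0,\eps_0)\ge1/4$. Iterating \eqref{step} gives energies $E_k$ with $|E_k-E_0|\le4\eps_0$ and $\mu(E_k,2^{-k}\eps_0)\ge1/4$ for all $k$. On the other hand, by the limiting absorption principle, $\langle r\rangle^{-1}dE_{\Delta_g}(t)\langle r\rangle^{-1}$ is bounded for $|t-E_0|\le1$. Hence $\mu(E_k,\eps)\le C(E_0)\,\eps^{1-2\nu}$, which tends to zero with $\eps$. This contradiction proves Theorem~\ref{BR}.\qed

\section{Conclusion}

Theorem~\ref{main} gives the exact range of $p$, and the exact endpoint growth, for the class of manifolds satisfying the pressure condition. It does not decide the endpoint for each individual manifold in that class, and the following problems remain open.
\begin{itemize}
\item Decide whether \eqref{restr} holds at $p_c$ under the pressure condition when \eqref{nonsplit} fails but $E^u\ne\mc V$ at every point of $K$.
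\item Decide whether hyperbolicity and \eqref{res} suffice for parts (A) and (B). Apart from \eqref{res}, we used the pressure condition only in Lemma~\ref{dyn}(i), and that lemma is needed only at points where \eqref{nonsplit} fails.
\end{itemize}

\end{document}
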